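\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bx}{\mathbf{x}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Constant mean curvature surfaces \\ condensing on geodesic nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every nondegenerate stationary geodesic net in an oriented Riemannian three-manifold is the limit, as $H\to+\infty$, of closed surfaces of constant mean curvature $H$. No symmetry is assumed, the weights and the valences are arbitrary, and every large $H$ is attained. The surfaces bound immersed handlebodies. They are embedded if the net is embedded and its edges meet in threes at $120^\circ$.

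As an application, in a closed negatively curved three-manifold every homomorphism from a finitely generated free group to the fundamental group, with noncyclic image, is induced by an immersed handlebody whose boundary has any prescribed large mean curvature.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth oriented Riemannian three-manifold. Closed surfaces of constant mean curvature $H$, the average of the principal curvatures, are the critical points of
\[
{\rm Area}-2H\,{\rm Volume}.
\]
When $H$ is large the enclosed region is thin, and a basic problem is to determine on which subsets of $M$ such surfaces can condense as $H\to+\infty$.

Ye \cite{Ye} constructed spheres condensing at nondegenerate critical points of the scalar curvature. Mazzeo and Pacard \cite{MP2} constructed tubes condensing on a nondegenerate closed geodesic, for $H$ outside a resonant set. Their result was extended to minimal submanifolds in \cite{MMP}, and surfaces of Delaunay type along a closed geodesic were obtained in \cite{Ma}. Under a symmetry assumption, Butscher and Mazzeo \cite{BM} found chains of spheres condensing on geodesic segments and rays. The min-max theory of \cite{ZZ} gives a surface for each $H$ in a closed manifold, but prescribes neither its position nor its topology.

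These results leave open the case of the simplest singular stationary sets, namely geodesic nets (see \cite{AA}). Surfaces modelled on balanced graphs are known in Euclidean space, by the work of Kapouleas \cite{K} (see also \cite{BK}), and along special configurations in round spheres \cite{B}. To our knowledge no such construction was available in a general metric. We give one here.

By a {\em geodesic net} we mean a finite connected graph $\Gamma$, possibly with loops and multiple edges, together with weights $w_e>0$ and a continuous map to $M$ which sends each oriented edge $e$ to a unit speed geodesic $\gamma_e:[0,L_e]\to M$, with $L_e>0$. At each vertex we require that
\begin{equation}\label{bal}
\sum \sigma_e\, w_e\,\gamma_e'=0,
\end{equation}
where the sum runs over the ends of edges at that vertex, with $\sigma_e=1$ at an initial point and $\sigma_e=-1$ at a terminal point. We also require that the vectors in \eqref{bal} do not all lie on one line. For an embedded net this only says that the valence is at least three. In general the map need not be injective.

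Condition \eqref{bal} says that $\Gamma$ is stationary for $\sum_e w_eL_e$. The second variation is
\begin{equation}\label{B}
B(V)=\sum_e w_e\int_0^{L_e}\Big(|\nabla_{\gamma_e'}V^\perp|^2-\langle {\rm Rm}(V^\perp,\gamma_e')\gamma_e',V^\perp\rangle\Big)\,dt .
\end{equation}
Here $V$ is a vector field along $\Gamma$, of class $H^1$ on the edges and continuous at the vertices, and $V^\perp$ is its part normal to the edges. Let $\cV$ be the space of such fields, two of them being identified if they have the same normal part. The net is {\em nondegenerate} if $B$ has trivial kernel on $\cV$. This always holds in negative curvature. For a generic metric on a closed manifold, it holds for all embedded nets with integer weights \cite{S}.

Our main result is the following.

\begin{theorem}\label{MAIN}
Let $\Gamma$ be a nondegenerate geodesic net in $(M,g)$, with first Betti number $b$. There exist $H_0$, $C>0$ such that for every $H\ge H_0$ there is a closed connected surface $\Sigma_H$ of genus $b$ and constant mean curvature $H$ with these properties.
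\begin{itemize}
\item[(i)] $\Sigma_H$ is Alexandrov embedded: it bounds an immersed handlebody, into which its mean curvature vector points. The handlebody is homotopy equivalent to $\Gamma$, and its immersion is homotopic to the map $\Gamma\to M$.
\item[(ii)] The Hausdorff distance between $\Sigma_H$ and the net is at most $CH^{-3/4}$. The area of $\Sigma_H$ is at most $C/H$, and its principal curvatures are bounded by $CH$.
\item[(iii)] If $\Gamma$ is embedded, all its vertices have valence three and all its weights are equal, then $\Sigma_H$ is embedded.
\end{itemize}
\end{theorem}

Along the edge $e$, the surface is modelled on a Delaunay unduloid whose force is proportional to $w_e$. Apart from nondegeneracy, nothing is assumed on the metric; in particular the scalar curvature plays no role. In negative curvature the theorem yields surfaces in prescribed homotopy classes:

\begin{theorem}\label{NEG}
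Let $M$ be closed, with negative sectional curvature, and let $\varrho$ be a homomorphism from the free group of rank $b\ge2$ to $\pi_1(M)$ whose image is not cyclic. Then, for all sufficiently large $H$, there is an immersed handlebody of genus $b$ which induces $\varrho$, up to conjugation, and whose boundary has constant mean curvature $H$.
\end{theorem}

At the vertices we use triunduloids. These were classified by Gro{\ss}e-Brauckmann, Kusner and Sullivan \cite{GKS} and shown to be nondegenerate in \cite{GKKRS}. We also use the linear theory of Kusner, Mazzeo and Pollack \cite{KMP}. The idea of cancelling obstructions by small dislocations of the pieces is due to Kapouleas \cite{K}, and the end-to-end gluing of Delaunay ends appears in \cite{R}.

Two further points make the construction work in a general metric. First, an edge contains a number of periods of order $H$, so that errors accumulate along it. We cut it into cells of about $\log H$ periods and allow a dislocation between any two consecutive cells. Each dislocation turns out to be $o(1/H)$, so their sum is a small perturbation of a finite-dimensional shooting problem. Second, the period of an unduloid depends on its force, so a tube with a fixed number of periods behaves like a spring. The relevant Hessian is therefore a finite rank perturbation of \eqref{B}, and we prove that it is invertible whenever the necks are small.

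We do not treat degenerate nets or ambient dimension larger than three. Outside the case (iii) we only claim Alexandrov embeddedness.

\medskip

In Section~\ref{secmod} we collect the facts on the Euclidean models and derive a linear estimate. Section~\ref{secnet} is devoted to the shooting problem. Theorem~\ref{MAIN} is proved in Section~\ref{secth1}, and Theorem~\ref{NEG} in Section~\ref{secth2}.

\section{Euclidean models and linear estimates}\label{secmod}

In this section all surfaces lie in $\R^3$ and have mean curvature $1$ with respect to the inner normal $\nu$. The Jacobi operator $J=\Delta+|A|^2$ is the linearization of twice the mean curvature.

For $f\in(0,\pi/2)$, consider the unduloid whose neck radius $\rho<1/2$ satisfies $f=2\pi\rho(1-\rho)$. The number $f$ is the length of its force vector, and $2\pi\rho$ is its necksize. Its period is the perimeter of the rolling ellipse, that is
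\[
T(f)=4\int_0^{\pi/2}\Big(\frac14\cos^2\phi+\frac{f}{2\pi}\sin^2\phi\Big)^{1/2}d\phi .
\]
Differentiating, we find $0<fT'(f)\le\sqrt{2f/\pi}$. Since $T\ge2$, it follows that
\begin{equation}\label{kappa}
\kappa(f):=\frac{T(f)}{fT'(f)}\longrightarrow+\infty\qquad\mbox{as }f\to0 .
\end{equation}

Fix a closed ray from the origin of $\R^3$, to be chosen later. For $F$ outside this ray, let $R(F)\in SO(3)$ depend smoothly on $F$ and satisfy $R(F)e_3=F/|F|$. If moreover $|F|<\pi/2$, we parametrize the unduloid of force $F$ by
\[
D_F(s,\theta)=T(|F|)\,s\,\frac{F}{|F|}+\rho_{|F|}(s)\,R(F)(\cos\theta,\sin\theta,0),
\]
where $\rho_f(s)$ is $1$-periodic and maximal at the integers. In these coordinates the two fundamental forms are $1$-periodic in $s$ and depend only on $f=|F|$. We denote the Jacobi operator by $J_f$.

For $m=(\xi,\eta)\in\R^3\times\R^3$ we set
\begin{equation}\label{W}
W_{F,m}:=\langle \xi+\partial_FD_F\cdot\eta,\ \nu\rangle .
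\end{equation}
The map $m\mapsto W_{F,m}$ is an isomorphism onto the six-dimensional space $\cW_f$ of Jacobi fields generated by translations, rotations and the change of necksize. This space depends only on $f$ and is invariant under integer shifts of $s$. Its elements grow at most linearly.

Given signs $\sigma_1,\sigma_2,\sigma_3$, we call a triple $F=(F_1,F_2,F_3)$ {\em balanced} if $\sum\sigma_jF_j=0$. The next statement gathers known results.

\begin{proposition}\label{TRI}
Let $G$ be a balanced triple of pairwise linearly independent vectors, none of which lies on the excluded ray. For every small $\tau>0$ there is a smooth family of Alexandrov embedded immersions $Y_F$ of the thrice punctured sphere, with mean curvature $1$, defined for balanced $F$ near $\tau G$, with the following properties.
\begin{itemize}
\item[(a)] The $j$-th end has coordinates $(s,\theta)$, with $\sigma_js\ge0$, in which
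\[
Y_F=b_j(F)+D_{F_j}(s,\theta)+O(e^{-\mu_0|s|}).
\]
Here $\mu_0>0$, the point $b_j(F)$ is smooth in $F$, and the estimate may be differentiated in $s$, $\theta$ and $F$.
\item[(b)] $Y_F$ has no nonzero square integrable Jacobi field.
\item[(c)] If $|G_1|=|G_2|=|G_3|$, there are arbitrarily small $\tau$ for which $Y_{\tau G}$ can be taken embedded.
\end{itemize}
\end{proposition}

\begin{proof}
A triunduloid is a complete Alexandrov embedded surface of mean curvature $1$, genus zero and three ends. Its ends converge exponentially to unduloids, and their outward forces sum to zero \cite{KKS}. By \cite{GKS}, triunduloids up to rigid motions correspond to triples of distinct points of the unit sphere up to rotations, and the three spherical distances are the necksizes. By \cite{GKKRS}, triunduloids satisfy (b), and this correspondence is an analytic diffeomorphism.

The necksizes corresponding to the forces $\tau|G_j|$ are $\tau|G_j|+O(\tau^2)$. For small $\tau$ they satisfy the strict triangle inequalities and their sum is less than $2\pi$. Hence they are attained, and they are smooth local coordinates on the moduli space. A balanced triple is determined by its three lengths up to a rotation. Rotating, we obtain a smooth family with outward forces $\sigma_jF_j$.

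By \cite{KMP}, the surfaces near a nondegenerate one are exponentially decaying normal graphs, depending smoothly on the parameters, over surfaces whose ends are the deformed unduloids. Using the coordinates of these unduloids we get (a). Finally, (c) is provided by the embedded surfaces of Kapouleas \cite{K} with dihedral symmetry, modelled on three coplanar rays at $120^\circ$ with equal small weights.
\end{proof}

Let now $\Sigma$ be a fixed unduloid $D_F$ or a fixed triunduloid $Y_F$, with $k=2$ or $k=3$ ends and Jacobi operator $J$. We extend $|s|$ by zero to the compact core. Let $\zeta_j$ be a cutoff on the $j$-th end, equal to $0$ for $|s|\le1$ and to $1$ for $|s|\ge2$, and let $\cW^j$ be the space $\cW_f$ of that end. H\"older norms are taken in a metric equal to $ds^2+d\theta^2$ on the ends, and we write $C^{\ell,\alpha}_\delta=e^{-\delta|s|}C^{\ell,\alpha}$.

In both cases $\Sigma$ has no square integrable Jacobi field. Therefore, by \cite{KMP} (see \cite{MP1} for the H\"older setting), there is $\mu\in(0,\mu_0)$ such that, for $0<\delta\le\mu$ and $0<\alpha<1$,
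\begin{equation}\label{onto}
J:\ C^{2,\alpha}_\delta\oplus\bigoplus_{j=1}^k\zeta_j\cW^j\longrightarrow C^{0,\alpha}_\delta
\quad\mbox{is onto, with kernel of dimension }3k .
\end{equation}

\begin{lemma}\label{LIN}
There is a linear map which, to each H\"older continuous $h$ with compact support, assigns a function $v$ and fields $W_j\in\cW^j$ such that $J(v+\sum\zeta_jW_j)=h$. If $h$ is supported in $\{|s|\le\Lambda+1\}$, with $\Lambda\ge4$, then
\begin{align*}
\|v\|_{C^{2,\alpha}}+\sum_j|W_j|&\le C\,e^{\mu\Lambda/64}\,\|h\|_{C^{0,\alpha}},\\
\|v\|_{C^{2,\alpha}(|s|\ge3\Lambda/2)}&\le C\,e^{-\mu\Lambda/2}\,\|h\|_{C^{0,\alpha}},
\end{align*}
where $C$ depends only on $\Sigma$ and $\alpha$.
\end{lemma}

\begin{proof}
The kernels in \eqref{onto} are nested and have the same dimension, so they coincide for all $\delta$ and $\alpha$. Call this space $K$. By unique continuation, an element of $K$ is determined by its restriction to $\{|s|\le1\}$. Thus there is exactly one solution which is $L^2$-orthogonal to $K$ on that set, and it does not depend on $\delta$ or $\alpha$. By the open mapping theorem,
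\[
\|v\|_{C^{2,\alpha}_\delta}+\sum_j|W_j|\le C_\delta\|h\|_{C^{0,\alpha}_\delta}\le C_\delta\, e^{\delta\Lambda}\|h\|_{C^{0,\alpha}} .
\]
The choice $\delta=\mu/64$ gives the first estimate, and $\delta=\mu$ gives the second.
\end{proof}

\section{The shooting problem}\label{secnet}

An oriented three-manifold is parallelizable. We fix a global positive orthonormal frame and write $TM=M\times\R^3$. We first reduce to vertices of valence three.

\begin{lemma}\label{TREE}
Let $V_1,\dots,V_k$, with $k\ge3$, be nonzero vectors with zero sum, not all on one line. There is a tree with $k$ leaves, whose inner nodes have valence three, and an assignment of vectors to its oriented edges, changing sign with the orientation, such that the edge pointing to the $i$-th leaf carries $V_i$, and the three vectors leaving each inner node are pairwise linearly independent and have zero sum.
\end{lemma}

\begin{proof}
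The case $k=3$ is clear. For $k\ge4$ it suffices, by induction, to find two independent vectors whose replacement by their sum gives a family which is not contained in a line. Suppose that $V_1,V_2$ are independent and that this choice fails. Then $V_3,\dots,V_k$ lie on a line which contains neither $V_1$ nor $V_2$. So $V_1,V_3$ are independent, and the family obtained from them contains the independent vectors $V_2,V_4$.
\end{proof}

We apply Lemma~\ref{TREE} to the vectors in \eqref{bal} and replace each vertex of $\Gamma$ by the corresponding tree. We obtain a trivalent graph $\hat\Gamma$, homotopy equivalent to $\Gamma$. Its edges are the {\em long} edges of $\Gamma$, which carry the vectors $w_e\gamma_e'(t)$, and the {\em short} inner edges of the trees. We orient each short edge and call $w_e$ the length of its vector. A short edge is mapped to a point of $M$, and it is never a loop.

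The directions of all these vectors form a compact null subset of the unit sphere. We choose the excluded ray of Section~\ref{secmod} outside this set.

For $(p,F)\in TM$ with $0<|F|<\pi/2$, let $\gamma$ be the unit speed geodesic from $p$ in the direction of $F$, and set
\[
\Phi^\lambda(p,F):=\Big(\gamma\big(\lambda T(|F|)\big),\ |F|\,\gamma'\big(\lambda T(|F|)\big)\Big).
\]
This is a smooth local flow. For small $\tau>0$ we put
\[
f_e:=\tau w_e,\qquad
\lambda_e:=\begin{cases}L_e/T(f_e)&\mbox{if $e$ is long,}\\ 0&\mbox{if $e$ is short.}\end{cases}
\]

The unknown $\bx$ consists, for each vertex $v$ of $\hat\Gamma$, of a point $x_v\in M$ and a balanced triple $F_v$, with one vector for each end of an edge at $v$ and with the signs of \eqref{bal}. For an edge $e$, let $z_e^-(\bx)$ and $z_e^+(\bx)\in TM$ be the point and the vector assigned to its initial and terminal end. In local coordinates on $TM$, define
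\[
Z_e^0(\bx):=\Phi^{\lambda_e}\big(z_e^-(\bx)\big)-z_e^+(\bx).
\]
There are $9$ unknowns for each vertex and $6$ equations for each edge. These numbers agree in total, since $\hat\Gamma$ is trivalent. The net, with all its vectors multiplied by $\tau$, gives a zero $\bx^0$ of $Z^0=(Z^0_e)_e$.

\begin{lemma}\label{SHOOT}
For all sufficiently small $\tau$, the differential of $Z^0$ at $\bx^0$ is invertible.
\end{lemma}

\begin{proof}
The normal part of a field determines its values at the vertices, because the edges at a vertex are not all parallel. Hence $\sum_e\|V^\perp\|_{H^1}$ is a complete norm on $\cV$, and for each long edge the functional
\[
\ell_e(V):=\langle V,\gamma_e'\rangle(L_e)-\langle V,\gamma_e'\rangle(0)
\]
is well defined and continuous on $\cV$. For $k=(k_e)$ with positive entries, set
\[
B_k(V):=B(V)+\sum_e k_e\,\ell_e(V)^2 .
\]
This form is a compact perturbation of a coercive one, so the sum $\iota(k)$ of its index and its nullity is finite.

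Suppose that $k_e<k_e'$ for all $e$. Let $U$ be the sum of the negative eigenspaces and of the kernel of $B_{k'}$. Then $B_k\le0$ on $U$. If $V\in U$ and $B_k(V)=0$, then $V$ is in the kernel of $B_{k'}$ and all the $\ell_e(V)$ vanish. So $V$ is in the kernel of $B$, and $V=0$. Thus the index of $B_k$ is at least $\iota(k')$. In particular,
\begin{equation}\label{drop}
\iota(k)>\iota(k')\qquad\mbox{if $B_k$ has a nontrivial kernel.}
\end{equation}
Now take
\[
k_e(\tau):=\frac{w_e\,\kappa(\tau w_e)}{L_e}.
\]
By \eqref{kappa}, all these numbers tend to $+\infty$ as $\tau\to0$. If $B_{k(\tau)}$ were degenerate along a sequence $\tau\to0$, we could pass to a subsequence along which each $k_e$ increases strictly. Then \eqref{drop} would give an infinite strictly decreasing sequence of nonnegative integers. Hence $B_{k(\tau)}$ has trivial kernel for all small $\tau$.

Consider an element of the kernel of $dZ^0(\bx^0)$. The equations of the short edges say that all the nodes of a tree have the same displacement, and that the vector of a short edge has the same variation at its two ends. The variations of the long geodesics therefore define $V\in\cV$, with $V^\perp$ a Jacobi field on each edge.

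Let $\dot f_e$ be the variation of the length of the vector on the long edge $e$. The geodesic has length $\lambda_eT(f_e)$, so $\ell_e(V)=\lambda_eT'(f_e)\dot f_e$, that is, $\dot f_e=\tau k_e(\tau)\ell_e(V)$. The covariant variation of the vector $f_e\gamma_e'$ is then
\begin{equation}\label{varF}
\tau\Big(w_e\nabla_{\gamma_e'}V^\perp+k_e(\tau)\,\ell_e(V)\,\gamma_e'\Big).
\end{equation}
We add the linearized balancing conditions over the nodes of a tree. The short edges cancel, and we find that the signed sum of the vectors \eqref{varF} vanishes at each vertex of $\Gamma$. After an integration by parts, this says that $V$ is in the kernel of $B_{k(\tau)}$. Hence $V=0$ in $\cV$.

It follows that the vertices do not move and that \eqref{varF} vanishes. The variations of the vectors on the short edges then vanish too, by induction from the leaves of the trees.
\end{proof}

\section{Proof of Theorem~\ref{MAIN}}\label{secth1}

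We fix $\tau$ so small that Lemma~\ref{SHOOT} holds and that Proposition~\ref{TRI} applies at every vertex of $\hat\Gamma$. In case (iii) we also choose it so that the triunduloids are embedded. Only finitely many reference unduloids and triunduloids occur, up to rotations, and we take one exponent $\mu$ for all of them. We set
\[
r:=\frac1H,\qquad \Lambda:=\Big\lceil\frac4\mu\log\frac1r\Big\rceil,\qquad \eps:=r^{3/4},
\]
so that
\begin{equation}\label{sizes}
e^{-\mu\Lambda/2}\le r^2,\qquad e^{\mu\Lambda/64}\le Cr^{-1/16}.
\end{equation}
From now on $r$ is small and constants do not depend on $r$. We look for a surface of mean curvature $1$ in the metric $g_r=r^{-2}g$. For an immersion $X$, we denote by $\cH(X)$ twice its mean curvature in $g_r$, minus $2$. Error terms for immersions and charts are measured in $C^5$ on sets of unit size.

\medskip

{\em Step 1. Charts.} For $p\in M$ and $x,F\in\R^3$, let
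\[
E_p(x):=\exp_p(rx),\qquad \Pi_p(x,F):=\big(E_p(x),PF\big)\in TM,
\]
where $P$ is the parallel transport along the radial geodesic from $p$ to $E_p(x)$. For $|x|\le C\Lambda$ the metric $E_p^*g_r$ is Euclidean up to $O(r^2\Lambda^2)$. In our frame, $P$ is a rotation with $P=I+O(r\Lambda)$.

Let $(q,G)=\Pi_p(x,F)$. Two systems of normal coordinates differ by an isometry up to terms of third order. Therefore, for $|x|,|y|\le C\Lambda$,
\begin{equation}\label{chart}
E_q^{-1}\big(E_p(x+y)\big)=Py+O(r^2\Lambda^3).
\end{equation}
Moreover $R(G)^{-1}PR(F)$ is a rotation about $e_3$, and it is $O(r\Lambda)$-close to the identity. Hence
\begin{equation}\label{twist}
PD_F(t,\theta)=D_G(t,\theta+\vartheta),\qquad\mbox{with }\vartheta=O(r\Lambda).
\end{equation}

\medskip

{\em Step 2. The abstract surface.} For each edge of $\hat\Gamma$ let
\[
N_e:=\max\big\{1,\lfloor\lambda_e/(2r\Lambda)\rfloor\big\}.
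\]
We join the cores of the reference triunduloids by the cylinders $[0,2\Lambda N_e]\times S^1$, with coordinates $(s,\theta)$. The coordinates of the triunduloid at the initial end are $(s,\theta)$, and those at the terminal end are $(s-2\Lambda N_e,\theta)$. The result is a closed surface $S$ of genus $b$. Its H\"older norms are defined as in Section~\ref{secmod}.

The circles $s=(2i+1)\Lambda$, with $0\le i<N_e$, are called {\em junctions}. They divide $S$ into {\em cells}. Each cell $a$ has a reference model $\Sigma_a$, with Jacobi operator $J_a$ and coordinate $s_a$, and it corresponds to $\{|s_a|\le\Lambda\}$. The model is the triunduloid given by $\bx^0$ for a vertex cell, and the unduloid of force $f_e$ for a cell inside the edge $e$.

We regard $S_a:=\{|s_a|\le3\Lambda/2+1\}$ as a subset of both $\Sigma_a$ and $S$. Each point of $S$ lies in at most two of these sets. On their overlaps the operators $J_a$ agree with $J_{f_e}$ up to $O(r^2)$, by \eqref{sizes}.

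At a junction $j$, located at $s=s_j$, we write $t=s-s_j$. We fix a cutoff $\chi(t)$ equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$. The functions $1-\chi$ and $\chi$ define a partition of unity $\varphi_a$ on $S$, with $\varphi_a$ supported in $\{|s_a|\le\Lambda+1\}$.

\medskip

{\em Step 3. Placing the cells.} Suppose that we are given a dislocation $m_j=(\xi_j,\eta_j)\in\R^6$ at each junction, with
\begin{equation}\label{msize}
|m|:=\max_j|m_j|\le r^{7/4}.
\end{equation}
We define
\[
\Psi_j(q,G):=\Pi_q(\xi_j,G+\eta_j).
\]
On compact subsets of $TM$, this map is $O(|m|)$-close to the identity in $C^1$.

For $\bx$ near $\bx^0$ and a vertex $v$, the $i$-th end of $Y_{F_v}$ determines the {\em junction state}
\[
\Pi_{x_v}\Big(b_i(F_v)+\sigma_i\Lambda\,T(|F_{v,i}|)\frac{F_{v,i}}{|F_{v,i}|},\ F_{v,i}\Big).
\]
As a function of $\bx$, it is $O(r\Lambda)$-close in $C^1$ to $(x_v,F_{v,i})$.

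Along an edge $e$, we start from the junction state of its initial vertex. We apply $\Psi_j$ for the first junction, then $\Phi^{2r\Lambda}$, then $\Psi_j$ for the second junction, and so on, ending with $\Psi_j$ for the last junction. Let $Z_e(\bx,m)$ be the difference between the result and the junction state of the terminal vertex.

The total time of the flow is $\lambda_e+O(r\Lambda)$. After conjugation by the flow, each $\Psi_j$ is still $O(|m|)$-close to the identity in $C^1$, and there are at most $C/(r\Lambda)$ of these maps. Consequently, on a fixed neighborhood of $\bx^0$,
\[
\|Z(\cdot,m)-Z^0\|_{C^1}\le C\Big(r\Lambda+\frac{|m|}{r\Lambda}\Big)=o(\eps).
\]
By Lemma~\ref{SHOOT} and the inverse function theorem, $Z(\bx,m)=0$ has a unique solution $\bx(m)$ near $\bx^0$. It is continuous in $m$, and $|\bx(m)-\bx^0|\le\eps$.

We take $\bx=\bx(m)$. At each junction we then have a state $(q_j,G_j)$ before the dislocation, and the state $\Psi_j(q_j,G_j)$ after it. The same estimate shows that $(q_j,G_j)$ is within $\eps$ of the reference state
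\[
(q_j^0,G_j^0):=\Phi^{rs_j}\big(z_e^-(\bx^0)\big).
\]
For a vertex cell we set $p_a:=x_v$ and $X_a:=E_{p_a}\circ Y_{F_v}$. For a cell inside an edge, which follows the junction $j$, we set
\[
(p_a,F_a):=\Phi^{r\Lambda}\big(\Psi_j(q_j,G_j)\big),\qquad X_a:=E_{p_a}\circ D_{F_a}.
\]

\medskip

{\em Step 4. The approximate solution.} Let $j$ be a junction, preceded by the cell $a$ and followed by the cell $a'$. We use \eqref{chart}, \eqref{twist}, Proposition~\ref{TRI}(a) and \eqref{sizes}. In the chart $E_{q_j}$, for $|t|\le2$, they give
\begin{equation}\label{two}
\begin{split}
X_a&=D_{G_j}(t,\theta+\vartheta)+O(r^2\Lambda^3),\\
X_{a'}&=\xi_j+D_{G_j+\eta_j}(t,\theta+\vartheta')+O(r^2\Lambda^3),
\end{split}
\end{equation}
with $\vartheta,\vartheta'=O(r\Lambda)$. For the second line, one passes first to the chart centered at $E_{q_j}(\xi_j)$, and then to $E_{q_j}$.

We define an immersion $X_m:S\to M$ as follows. On the band $|t|\le1$ it is $(1-\chi)X_a+\chi X_{a'}$, computed in this chart. On the rest of each cell $a$ it is $X_a$.

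Outside the bands, $\cH(X_m)=O(r^2\Lambda^2)$. On a band, \eqref{two} gives $X_m=D_{G_j}+V$ with $V=O(r\Lambda)$. The shifts in $\theta$ are tangential to first order. So, by \eqref{W} and \eqref{msize},
\[
\langle V,\nu\rangle=\chi\,W_{G_j,m_j}+O(r^2\Lambda^3).
\]
Since $D_{G_j}$ has constant mean curvature, the tangential part of $V$ contributes to $\cH$ only through quadratic terms. Replacing $G_j$ by $G_j^0$ costs $O(\eps|m|)=O(r^{5/2})$. We conclude that
\begin{equation}\label{Hm}
\cH(X_m)=\sum_jJ_{f_e}\big(\chi\,W_{G_j^0,m_j}\big)+O(r^2\Lambda^3)\qquad\mbox{in }C^{0,1/2}(S),
\end{equation}
where $e$ is the edge containing $j$. The $j$-th term of the sum is supported in the band of $j$.

Let $\mathcal J=\Delta+|A|^2+{\rm Ric}(\nu,\nu)$ be the Jacobi operator of $X_m$ in $g_r$. The forces of all the pieces are within $C\eps$ of the reference ones. Moreover, the fundamental forms of $D_F$ and $Y_F$ are Lipschitz in $F$, uniformly in $s$. Together with \eqref{two}, this shows that
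\begin{equation}\label{JJ}
\mbox{the coefficients of $\mathcal J-J_a$ are $O(\eps)$ in $C^1(S_a)$.}
\end{equation}
For small $u\in C^{2,1/2}(S)$, let $X_{m,u}$ be the normal graph of $u$ over $X_m$ in the metric $g_r$. The immersions $X_m$ have uniformly bounded geometry, so
\begin{equation}\label{exp}
\cH(X_{m,u})=\cH(X_m)+\mathcal Ju+O\big(\|u\|_{C^{2,1/2}}^2\big).
\end{equation}

\medskip

{\em Step 5. The correction.} Let
\[
\mathcal B:=\big\{h\in C^{0,1/2}(S):\ \|h\|_{C^{0,1/2}}\le r^{15/8}\big\}.
\]
Given $h\in\mathcal B$, we apply Lemma~\ref{LIN} to $\varphi_ah$ on $\Sigma_a$, and obtain a function $v_a$ and fields $W_{a,i}$, one for each end. Let $\omega_a$ be a cutoff with uniformly bounded derivatives, equal to $1$ for $|s_a|\le3\Lambda/2$ and supported in $S_a$. We set
\[
u_a:=\omega_av_a+\varphi_a\sum_i\zeta_iW_{a,i},\qquad u:=\sum_au_a .
\]
On $\Sigma_a$ we have
\begin{equation}\label{Ju}
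J_au_a=\varphi_ah+J_a\big((\omega_a-1)v_a\big)+\sum_iJ_a\big((\varphi_a-1)W_{a,i}\big),
\end{equation}
where the $i$-th term of the sum is supported on the $i$-th end. By Lemma~\ref{LIN} and \eqref{sizes}, the second term on the right is $O(r^2\|h\|)$. In the last terms we may replace $J_a$ by $J_{f_e}$, again with an error $O(r^2\|h\|)$, by Proposition~\ref{TRI}(a).

Consider a junction $j$ between $a$ and $a'$. Let $W^-_j$ and $W^+_j$ be the fields produced by $a$ and $a'$ on the ends which face $j$. Written in the coordinates $(t,\theta)$, both belong to $\cW_{f_e}$. There we have $\varphi_a-1=-\chi$ and $\varphi_{a'}-1=\chi-1$. Since $J_{f_e}W_j^+=0$, the two corresponding terms in \eqref{Ju} add up to $J_{f_e}\big(\chi(W_j^+-W_j^-)\big)$. We define $m_j$ by
\[
W_{G_j^0,m_j}=W_j^--W_j^+ .
\]
Then, summing \eqref{Ju} over the cells,
\begin{equation}\label{cancel}
\sum_aJ_au_a+\sum_jJ_{f_e}\big(\chi\,W_{G_j^0,m_j}\big)=h+O(r^2\|h\|).
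\end{equation}
The fields in $\cW_{f_e}$ grow at most linearly. So Lemma~\ref{LIN} and \eqref{sizes} give
\begin{equation}\label{um}
\max_a\|u_a\|_{C^{2,1/2}}+\|u\|_{C^{2,1/2}}+|m|\le C\Lambda\,r^{-1/16}\,r^{15/8}\le r^{7/4}.
\end{equation}
In particular \eqref{msize} holds, and $X_{m,u}$ is defined. Notice that $u$ and $m$ depend linearly on $h$, and that their construction involves only the reference models.

\medskip

{\em Step 6. The fixed point.} Combining \eqref{Hm}, \eqref{JJ}, \eqref{exp}, \eqref{cancel} and \eqref{um}, we obtain
\[
\|\cH(X_{m,u})-h\|_{C^{0,1/2}}\le C\big(r^2\Lambda^3+\eps\, r^{7/4}+r^{7/2}\big)\le r^{15/8}.
\]
Thus the map $h\mapsto h-\cH(X_{m,u})$ sends $\mathcal B$ to itself. The set $\mathcal B$ is convex and compact in $C^{0,1/4}(S)$. The map is continuous in this topology, because Lemma~\ref{LIN} holds also with $\alpha=1/4$ and $X_m$ depends continuously on $m$.

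By Schauder's theorem there is a fixed point, and for it $\cH(X_{m,u})=0$. By elliptic regularity the corresponding surface $\Sigma_H$ is smooth. In the metric $g$ it has constant mean curvature $1/r=H$.

\medskip

{\em Step 7. Geometry of the solution.} Write $X=X_{m,u}$. In the metric $g_r$, the surface has bounded curvature and area at most $C/r$. In the metric $g$, the centers $p_a$ are within $C\eps$ of the corresponding points of the net, and each cell has diameter at most $Cr\Lambda$. This proves (ii).

To prove (i), fix a large $s_0$. On a cylinder of $S$, consider a stretch of bounded length at distance at least $s_0$ from the cores. In a chart, its image is $C^1$-close to a piece of an unduloid, so it bounds an embedded solid tube. These tubes agree on their overlaps and form an immersed solid cylinder along each edge.

On the part $\{|s|\le s_0+1\}$ of a vertex cell, $E_{x_v}^{-1}\circ X$ converges in $C^1$ to the reference triunduloid as $r\to0$. The immersed solid bounded by the triunduloid can therefore be deformed, in a collar, so that it is bounded by $X$ and matches the three tubes. Together these pieces form an immersed handlebody with spine $\hat\Gamma$, lying on the side of the inner normal. The spine is mapped uniformly close to the net, with the short edges collapsed, so the two maps are homotopic. This proves (i).

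Finally, assume the hypotheses of (iii). Then $\hat\Gamma=\Gamma$. Let $c:\Gamma\to M$ be the map which joins the centers of consecutive cells by geodesics, parametrized proportionally to $s$. In the chart at $p_a$, the next center is $2\Lambda T(|F|)F/|F|+O(1)$, where $F$ is the force of the cell $a$ along that edge. Hence $c$ converges to the net uniformly, together with its one-sided derivatives on the edges.

The net is embedded and its edges leave each vertex in distinct directions. So there is $c_0>0$ such that, for small $r$,
\[
{\rm dist}_g\big(c(y),c(y')\big)\ge c_0\,{\rm dist}_\Gamma(y,y')\qquad\mbox{for all }y,y'\in\Gamma .
\]
Each point of $\Sigma_H$ is within $Cr$ of the point of $c$ with the same coordinate $s$. Therefore two points of $S$ with the same image under $X$ are at bounded distance in $S$.

Suppose that two distinct such points exist along a sequence $r\to0$. After a choice of charts and along a subsequence, $X$ converges in $C^1$, on a bounded set containing both points, to a piece of an unduloid or of a reference triunduloid. These are embedded, and embeddings of compact sets are stable under small $C^1$ perturbations. This contradiction proves (iii) and completes the proof of Theorem~\ref{MAIN}. \qed

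\section{Proof of Theorem~\ref{NEG}}\label{secth2}

Let $a_1,\dots,a_b\in\pi_1(M)$ be the images of a basis of the free group. At least one of them is nontrivial. Multiplying the other basis elements by that one if necessary, we may assume that all the $a_i$ are nontrivial. On the universal cover $\tilde M$, consider the smooth function
\[
\mathcal L(x):=\sum_{i=1}^b{\rm dist}(x,a_ix).
\]

This function is proper. Otherwise it would be bounded along a sequence converging to a point at infinity, and this point would be fixed by all the $a_i$. But the stabilizer in $\pi_1(M)$ of a point at infinity is cyclic, contrary to the hypothesis on $\varrho$.

Let $x$ be a minimum point of $\mathcal L$. The geodesics from $x$ to $a_ix$ project to $b$ geodesic loops $\gamma_i$ with a common base point. The equation $\nabla\mathcal L(x)=0$ is \eqref{bal}, with all weights equal to $1$.

We claim that the tangent vectors at the vertex do not all lie on one line. If they did, we would have $\gamma_i'(L_i)=\pm\gamma_i'(0)$ for each $i$. The minus sign is impossible, since it gives $\gamma_i(L_i-t)=\gamma_i(t)$ and so $\gamma_i'(L_i/2)=0$. Thus every $\gamma_i$ would be a closed geodesic tangent to the same line, and all the $a_i$ would translate one geodesic through $x$. They would then generate a cyclic group, which is excluded.

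The loops therefore form a geodesic net with first Betti number $b$, which induces $\varrho$. Since the curvature is negative, \eqref{B} is positive whenever $V^\perp\ne0$, so the net is nondegenerate. The conclusion follows from Theorem~\ref{MAIN}(i). \qed

\end{document}
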